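\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Om}{\Omega}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vhi}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\sm}{\setminus}
\newcommand{\un}{\mathbf{1}}
\newcommand{\restr}{\mathbin{\llcorner}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\dv}{div}
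\DeclareMathOperator{\supp}{supp}

\title{Hyperbolic conservation laws with or without genuine nonlinearity: concentration of the entropy production on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bounded solutions with finite entropy production of one-dimensional strictly hyperbolic systems which admit Riemann coordinates, for instance $2\times2$ systems. We prove that all the entropy productions are concentrated on a single $1$-rectifiable set, provided that for each characteristic family either the speed is strictly monotone or the Riemann invariant has small oscillation. Thus no nonlinearity is needed for small solutions, and no smallness is needed for genuinely nonlinear systems. An example shows that the conclusion can fail when neither condition holds. For scalar equations we obtain concentration for every Lipschitz flux.

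The proofs rest on a result about two planar vector fields with disjoint supports: their common sinks are corners of the level sets of a stream function, and these corners lie on Lipschitz curves.
\end{abstract}

\section{Introduction}

Let $n\ge1$ and let $R=I_1\times\dots\times I_n$ be a product of compact intervals of positive length. We are given smooth maps $U,F:R\to\R^n$ and smooth functions $\lambda_1,\dots,\lambda_n:R\to\R$ such that, everywhere in $R$,
\be\label{hyp}
DU\ \text{is invertible},\qquad \pt_iF=\lambda_i\,\pt_iU,\qquad \lambda_i\ne\lambda_j\quad\text{for }i\ne j.
\ee
On an open set $\Om\subset\R^2$, with points $p=(t,x)$, we consider the measurable maps $w:\Om\to R$ which solve
\be\label{system}
\pt_t\,U(w)+\pt_x\,F(w)=0
\ee
in the sense of distributions. With $u=U(w)$ and $f=F\circ U^{-1}$, this is the strictly hyperbolic system $\pt_tu+\pt_xf(u)=0$ written in Riemann coordinates. Every smooth strictly hyperbolic $2\times2$ system takes this form near any given state. For $n\ge3$ these are the \emph{rich}, or \emph{semi-Hamiltonian}, systems, see~\cite{Tsa} and~\cite[Chapter~12]{Ser}.

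An \emph{entropy pair} is a smooth map $P=(\eta,q):R\to\R^2$ such that $\pt_iq=\lambda_i\pt_i\eta$ for every $i$. Its \emph{production} is the distribution
\[
\mu_P:=\dv P(w)=\pt_t\,\eta(w)+\pt_x\,q(w).
\]

\begin{definition}\label{def:fep}
A solution $w$ has \emph{finite entropy production} if there is a nonnegative Radon measure $\nu$ on $\Om$ such that every $\mu_P$ is a Radon measure and
\be\label{fep}
|\mu_P|\le\|P\|_{C^2(R)}\,\nu.
\ee
\end{definition}

\begin{remark}
Assume that some pair $P_0=(\eta_0,q_0)$ has a positive definite Hessian $D_u^2\eta_0$. If $w$ is an entropy solution, meaning that $\mu_P\le0$ whenever $D^2_u\eta\ge0$, then~\eqref{fep} holds with $\nu=-C\mu_{P_0}$. It also holds for almost everywhere limits of solutions $u^\eps$ of $\pt_tu+\pt_xf(u)=\eps\pt_x^2u$ with values in $U(R)$, such as those of~\cite{DiP}. In that case $\nu$ is a multiple of a weak limit of $\eps|\pt_xu^\eps|^2$. Definition~\ref{def:fep} itself imposes no sign.
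\end{remark}

If $w$ has bounded variation, the chain rule shows that the measures $\mu_P$ are carried by the jump set. The \emph{concentration problem} asks whether they are still carried by a $1$-rectifiable set when $w$ is merely bounded.

For scalar equations the question goes back to De~Lellis, Otto and Westdickenberg~\cite{DOW}. In one space dimension it was answered for entropy solutions by De~Lellis and Rivi\`ere~\cite{DR}, and by Bianchini and Marconi~\cite{BM} for all smooth fluxes. For solutions with finite entropy production, Marconi~\cite{Mar} treated Burgers' equation, and Ancona, Marconi and Talamini~\cite{AMT2} treated fluxes satisfying a non-degeneracy condition.

Much less is known for systems, see~\cite{Bre} for a survey of open problems. Concentration is proved in~\cite{AMT2} for isentropic gas dynamics with $\gamma=3$, where smooth solutions decouple into two Burgers equations. For genuinely nonlinear $2\times2$ systems, a kinetic formulation is derived in~\cite{AMT1}, and solutions are shown to have vanishing mean oscillation outside a candidate jump set, see also~\cite{Tal}. To our knowledge, concentration had not been established for these systems in general, nor for general systems without genuine nonlinearity.

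\subsection{The case of systems}

Our main result is the following.

\begin{theorem}\label{thm:main}
There exists $\delta>0$, depending only on $R$, $U$ and $F$, with the following property. Let $w$ be a solution of~\eqref{system} with finite entropy production. Assume that for each $i\in\{1,\dots,n\}$ at least one of these conditions holds:
\begin{enumerate}[(a)]
\item $\lambda_i$ is strictly monotone on every segment of $R$ parallel to the $i$-th axis;
\item $w_i$ takes its values in an interval of length at most $\delta$.
\end{enumerate}
Then there is a $1$-rectifiable set $J\subset\Om$ such that, for every entropy pair $P$,
\[
\mu_P=m_P\,\HH^1\restr J\qquad\text{for some Borel function }m_P.
\]
\end{theorem}

Condition (a) follows from genuine nonlinearity, which is the condition $\pt_i\lambda_i\ne0$. It covers isentropic gas dynamics for every $\gamma>1$, with no smallness assumption, as long as $R$ does not touch the vacuum. Condition (b) puts no restriction on the flux. It covers, for instance, solutions of small amplitude of one-dimensional elasticity, whatever the inflection points or affine pieces of the stress.

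The assumptions cannot simply be removed.

\begin{proposition}\label{prop:example}
There exist a system~\eqref{hyp} with $n=2$ and $U$ injective, a solution with finite entropy production, and an entropy pair $P$, such that $\mu_P\ne0$ while $|\mu_P|$ vanishes on every Borel set of Hausdorff dimension less than $2$.
\end{proposition}

\begin{remark}
In this example both fields are linearly degenerate and $U(R)$ is a spiral. We do not claim that the solution satisfies entropy inequalities. The present paper leaves open the case of large solutions of elasticity with inflection points. It does not treat the vacuum, nor systems without Riemann coordinates.
\end{remark}

\subsection{The case of two vector fields}

Theorem~\ref{thm:main} is deduced from a statement in which no conservation law appears. We write planar vector fields as $V=(\rho,j)$, so that $\dv V=\pt_t\rho+\pt_xj$, and we set $V\wedge V':=\rho j'-j\rho'$.

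\begin{theorem}\label{thm:planar}
For $k=1,2$, let $V_k=(\rho_k,j_k)\in L^\infty(\Om,\R^2)$ be such that $\mu_k:=\dv V_k$ is a Radon measure. Assume that for some $L>0$,
\be\label{cone}
|j_1|\le L\rho_1,\qquad|j_2|\le L\rho_2,\qquad\rho_1\rho_2=0\qquad\text{almost everywhere.}
\ee
\begin{enumerate}[(i)]
\item The measures $\min\big((\mu_1)_+,(\mu_2)_+\big)$ and $\min\big((\mu_1)_-,(\mu_2)_-\big)$ are concentrated on countably many $L$-Lipschitz graphs $x=\gamma(t)$.
\item Assume in addition that there are $c>0$ and $Z=(\rho_0,j_0)\in L^\infty(\Om,\R^2)$ such that $\dv Z$ is a Radon measure and, almost everywhere,
\be\label{transv}
\rho_0\ge c,\qquad Z\wedge V_1\ge c\rho_1,\qquad Z\wedge V_2\le-c\rho_2.
\ee
Then $\min(|\mu_1|,|\mu_2|)$ is concentrated on a $1$-rectifiable set.
\end{enumerate}
\end{theorem}

The main idea comes from Goldman and Merlet~\cite[Section~3.2]{GM}. They consider Lipschitz functions $h$ with $\pt_1h\,\pt_2h=0$ and decompose the defect measure $\pt_1\pt_2h$ along the level sets of $h$. Almost every level set is a polygon and the measure sits at its corners. Rectifiability is then obtained by following a corner as the level varies.

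In Theorem~\ref{thm:planar} there is no function $h$ to start with, since the fields have sources. We construct one by keeping only the trajectories of $V_1$ and $V_2$ which end at common points. The two resulting subfields have the same divergence, so their difference has a Lipschitz stream function. Each common sink is a corner of one of its level sets. Distinct level sets are nested, and this alone forces their corners to lie on a Lipschitz graph. In particular no angle between $V_1$ and $V_2$ is required, which is why nonlinearity plays no role in~(i).

A first consequence is that the non-degeneracy assumption of~\cite{AMT2} can be removed for scalar equations.

\begin{theorem}\label{thm:scalar}
Let $f:\R\to\R$ be locally Lipschitz and let $u\in L^\infty(\Om)$ solve $\pt_tu+\pt_xf(u)=0$. For $\xi\in\R$ set
\[
\kappa_\xi:=\dv\big[\un_{\{u>\xi\}}\,(u-\xi,f(u)-f(\xi))\big].
\]
There is a countable union $J$ of Lipschitz graphs which carries $\kappa_\xi$ for every $\xi$ such that $\kappa_\xi$ is a Radon measure. In particular, if $\int|\kappa_\xi|(\Om')\,d\xi<\infty$ for every $\Om'\Subset\Om$, then $J$ carries the production $\int\eta''(\xi)\kappa_\xi\,d\xi$ of every $C^2$ entropy $\eta$.
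\end{theorem}

For systems we apply Theorem~\ref{thm:planar} to entropy pairs supported on either side of a hyperplane $\{w_i=\xi\}$. Part (i) improves~\eqref{fep} away from a rectifiable set: the supremum norm of the second derivatives can be replaced by an $L^1$ norm. Under (a), part (ii) shows that away from a rectifiable set only a short interval of values of $w_i$ matters near each point. Under (b) this is obvious. The $L^1$ norm on a short interval is small, and we conclude by absorption.

\begin{remark}
Several ingredients are borrowed. Coupling two trajectories which meet at a point of the defect measure, and separating them by a rational point, is due to Marconi~\cite{Mar} and is also used in~\cite{AMT2}. There the trajectories are kinetic characteristics, and their order is determined by the convexity of the flux. Level sets of stream functions are used in~\cite{ABC,BG} to study planar transport. Entropies supported in a half-space are classical~\cite{Ser,PT}, and so is the use of exponential growth to make them positive~\cite{Lax}.
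\end{remark}

\subsection{Conventions and notation}

A set is \emph{$1$-rectifiable} if it is a Borel subset of a countable union of Lipschitz curves. Radon measures are signed and locally finite. We denote by $\mu_+$ and $\mu_-$ the positive and negative parts of $\mu$, and by $\min(\mu,\mu')$ the largest measure below two nonnegative measures $\mu$ and $\mu'$. We write $A\les B$ if $A\le CB$ for a constant $C$ depending only on $R$, $U$ and $F$. Linear combinations of the constant pairs and of the pairs $(U_k,F_k)$ are called \emph{trivial}. Their production vanishes by~\eqref{system}.

\subsection{Outline of the paper}

Section~\ref{sec:planar} contains the proofs of Theorems~\ref{thm:planar} and~\ref{thm:scalar}. In Section~\ref{sec:onesided} we construct one-sided entropy pairs, and in Section~\ref{sec:levels} we decompose the productions along the levels of a Riemann invariant. Theorem~\ref{thm:main} is proved in Section~\ref{sec:rect} and Proposition~\ref{prop:example} in Section~\ref{sec:example}.

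\section{The case of two vector fields}\label{sec:planar}

\subsection{Bounded fields with measure divergence}

We begin with a standard estimate.

\begin{lemma}\label{lem:density}
Let $V\in L^\infty(\Om,\R^2)$ be such that $\dv V$ is a Radon measure. Then
\be\label{density}
|\dv V|(E)\le2\pi\|V\|_\infty\,\HH^1(E)\qquad\text{for every Borel set }E\subset\Om.
\ee
Consequently, let $E$ be $1$-rectifiable and let $V^m\to V$ in $L^\infty$, where the $\dv V^m$ are Radon measures with $|\dv V^m|(E)=0$. Then $|\dv V|(E)=0$.
\end{lemma}

\begin{proof}
Let $\mu:=\dv V$. Testing with radial cut-off functions gives $|\mu(B_r(p))|\le2\pi r\|V\|_\infty$. For $|\mu|$-almost every $p$ we have $|\mu(B_r(p))|/|\mu|(B_r(p))\to1$ as $r\downarrow0$. Hence the upper $1$-density of $|\mu|$ is at most $\pi\|V\|_\infty$ at $|\mu|$-almost every point, and~\eqref{density} follows from~\cite[Theorem~2.56]{AFP}. For the last statement, apply~\eqref{density} to $V-V^m$ on the Borel subsets of $E$ of finite length.
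\end{proof}

We call \emph{trajectory} an $L$-Lipschitz function $\gamma$ defined on a compact interval $I_\gamma$ of positive length, and we identify it with its graph. We use Smirnov's decomposition theorem in the following form.

\begin{proposition}[{\cite[Theorem~C]{Smi}, see also~\cite{PS}}]\label{prop:smirnov}
Let $V=(\rho,j)\in L^\infty(\R^2,\R^2)$ have compact support and satisfy $|j|\le L\rho$. Assume that $\dv V$ is a finite measure. Then there is a finite nonnegative measure $\pi$ on trajectories such that:
\begin{enumerate}[(i)]
\item for every Borel function $\vhi\ge0$,
\[
\int_{\R^2}\vhi\,\rho=\int\!\!\int_{I_\gamma}\vhi(t,\gamma(t))\,dt\,d\pi(\gamma);
\]
\item for $\pi$-almost every $\gamma$ and almost every $t\in I_\gamma$, we have $\rho>0$ and $\dot\gamma(t)=j/\rho$ at the point $(t,\gamma(t))$;
\item the images of $\pi$ under the maps ``initial point'' and ``final point'' are $(\dv V)_+$ and $(\dv V)_-$ respectively.
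\end{enumerate}
\end{proposition}

The cited theorem writes an acyclic normal $1$-current as a superposition of arcs, with no cancellation in the mass or in the boundary. Our field is acyclic. Indeed, if $0\le\theta\le1$ and $\dv(\theta V)=0$, then testing with the function $t$ gives $\theta\rho=0$. The absence of cancellation means that the arcs are positively tangent to $V$, so they are trajectories.

\subsection{Construction of a stream function}

Let $V_1,V_2$ be as in Theorem~\ref{thm:planar}. The statement is local, and its hypotheses are preserved when $V_1$ and $V_2$ are multiplied by a smooth nonnegative cut-off function. We therefore assume that they are compactly supported in an open square $Q\Subset\Om$ with sides parallel to the axes, and we extend them by zero. We fix Borel representatives for which~\eqref{cone} holds everywhere.

Let $\pi_1,\pi_2$ be given by Proposition~\ref{prop:smirnov}. By point (i) there, almost every trajectory lies in $Q$ and spends no time in a given Lebesgue negligible set. A \emph{coupling} is a nonnegative measure $\Pi$ on pairs $(\gamma_1,\gamma_2)$ whose marginals are bounded above by $\pi_1$ and $\pi_2$.

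\begin{definition}
Let $\St=(t_0,t_1)\times\R$. A pair $(\gamma_1,\gamma_2)$ is
\begin{enumerate}[(i)]
\item a \emph{wedge} in $\St$ if both trajectories start before time $t_0$ and end at the same point $p\in\St$;
\item a \emph{chain} in $\St$ if $\gamma_1$ starts before time $t_0$ and ends at a point $p\in\St$, while $\gamma_2$ starts at $p$ and ends after time $t_1$.
\end{enumerate}
In both cases $p$ is called the \emph{corner} of the pair.
\end{definition}

\begin{lemma}\label{lem:stream}
Let $\Pi$ be a coupling concentrated either on wedges in $\St$ or on chains in $\St$, and let $\sigma$ be its image under the corner map. There is a Lipschitz function $h$ on $\overline\St$ such that:
\begin{enumerate}[(i)]
\item for $\Pi$-almost every pair, $h$ is constant on $(\gamma_1\cup\gamma_2)\cap\overline\St$;
\item $\sigma(\{h=s\})=0$ for every $s\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
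Since the marginals of $\Pi$ are bounded by $\pi_1$ and $\pi_2$, there are Borel functions $\theta_k$ with values in $[0,1]$ such that
\be\label{subfield}
\int_{\R^2}\vhi\,\theta_k\rho_k=\int\!\!\int_{I_{\gamma_k}}\vhi(t,\gamma_k(t))\,dt\,d\Pi\qquad\text{for every bounded Borel function }\vhi.
\ee
We take $\vhi=\nabla\psi\cdot V_k/\rho_k$ with $\psi\in C^1_c(\St)$. The inner integral is then the increment of $\psi$ along $\gamma_k$. Hence, in $\St$, we have $\dv(\theta_1V_1)=-\sigma$, while $\dv(\theta_2V_2)$ equals $-\sigma$ for wedges and $\sigma$ for chains. So there is a Lipschitz function $h$ with
\be\label{defh}
(\pt_xh,-\pt_th)=\theta_1V_1\mp\theta_2V_2\qquad\text{almost everywhere in }\St,
\ee
where the minus sign corresponds to wedges.

For almost every pair and almost every time, the point $(t,\gamma_1(t))$, if it lies in $\St$, is a point of differentiability of $h$ at which~\eqref{defh} holds, $\rho_1>0$ and $\dot\gamma_1=j_1/\rho_1$. At such a point $V_2=0$ by~\eqref{cone}, and so
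\[
\frac{d}{dt}h(t,\gamma_1(t))=-\theta_1j_1+\theta_1\rho_1\dot\gamma_1=0.
\]
The same holds along $\gamma_2$. Since the two trajectories share the corner, this proves~(i).

If $\sigma(\{h=s\})>0$, then (i) and~\eqref{subfield} show that $\theta_1\rho_1$ has positive integral over $\St\cap\{h=s\}$. But $|\pt_xh|=\theta_1\rho_1+\theta_2\rho_2$ by~\eqref{cone}, and $\nabla h=0$ almost everywhere on a level set. This contradiction proves (ii).
\end{proof}

\begin{remark}\label{rem:select}
We will use the lemma in the following way. Let $p_1,\dots,p_N\in\supp\sigma$, let $r>0$, and fix any set of pairs of full $\Pi$-measure. By (ii), we can select in this set $N$ pairs satisfying (i), with corners in $B_r(p_1),\dots,B_r(p_N)$, on which $h$ takes $N$ different values. Any two of these pairs are disjoint in $\overline\St$.
\end{remark}

\subsection{Rectifiability of the set of corners}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
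Composing all the fields with $p\mapsto-p$ preserves~\eqref{cone} and~\eqref{transv} and changes the sign of the divergences. It is therefore enough to treat $\min((\mu_1)_-,(\mu_2)_-)$ under the assumptions of (i), and $\min((\mu_1)_-,(\mu_2)_+)$ under those of (ii).

\step{Step 1. Proof of (i): reduction to wedges around a fixed point.}
Let $\bar\sigma:=\min((\mu_1)_-,(\mu_2)_-)$. We weight $\pi_k$ by the density $d\bar\sigma/d(\mu_k)_-$, evaluated at the final point. The final point has law $\bar\sigma$ under both weighted measures. Gluing them along this common law gives a coupling $\overline\Pi$ concentrated on pairs with the same final point, whose law is $\bar\sigma$.

For almost every pair we have $\rho_k(t,\gamma_k(t))>0$ for almost every $t\in I_{\gamma_k}$. As $\rho_1\rho_2=0$, the two trajectories cannot coincide on an interval. Hence there is a rational point $(t_0,x_0)$, with $t_0$ interior to $I_{\gamma_1}\cap I_{\gamma_2}$, such that $x_0$ lies strictly between $\gamma_1(t_0)$ and $\gamma_2(t_0)$.

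There are countably many such points, and the two possible orders are treated in the same way. So we fix $(t_0,x_0)$ and restrict $\overline\Pi$ to the pairs for which $t_0$ is interior to both intervals and
\be\label{straddle}
\gamma_1(t_0)<x_0<\gamma_2(t_0).
\ee
The restriction $\Pi$ is concentrated on wedges in $\St=(t_0,t_1)\times\R$, for $t_1$ large. It remains to show that the law $\sigma$ of their corners is supported in an $L$-Lipschitz graph.

\step{Step 2. Proof of (i): the wedges are nested.}
Let $(\gamma_1,\gamma_2)$ and $(\gamma_1',\gamma_2')$ be two wedges which satisfy~\eqref{straddle} and are disjoint in $\overline\St$. Denote their corners by $(\tau,y)$ and $(\tau',y')$, with $\tau\le\tau'$. At time $t_0$ we have $\gamma_1'<\gamma_2$ and $\gamma_1<\gamma_2'$. By disjointness these inequalities persist up to time $\tau$, so that
\[
\gamma_1'(\tau)<y<\gamma_2'(\tau).
\]
Both $\gamma_1'(\tau)$ and $\gamma_2'(\tau)$ are within distance $L(\tau'-\tau)$ of $y'$. Therefore
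\be\label{lipcorners}
|y-y'|\le L|\tau-\tau'|.
\ee
By Remark~\ref{rem:select}, inequality~\eqref{lipcorners} extends to any two points of $\supp\sigma$. This proves (i).

\step{Step 3. Proof of (ii): reduction to chains.}
We now glue the final points of $\pi_1$ to the initial points of $\pi_2$ along $\min((\mu_1)_-,(\mu_2)_+)$. Each pair obtained is a chain in some strip $\St=(t_0,t_1)\times\R$ with $t_0,t_1$ rational. We fix such a strip, denote by $\Pi$ the restriction of the coupling to the chains in $\St$, and denote by $\sigma$ the law of their corners. We shall prove that $\supp\sigma$ lies on a Lipschitz curve.

A chain with corner at time $\tau$ defines an $L$-Lipschitz function $\Gamma$ on $[t_0,t_1]$, equal to $\gamma_1$ before $\tau$ and to $\gamma_2$ after $\tau$. We set
\[
G(t):=\int_{t_0}^t(\rho_0\dot\Gamma-j_0)(s,\Gamma(s))\,ds.
\]
For almost every chain, $(s,\Gamma(s))$ is a Lebesgue point of $Z$ for almost every $s$. Moreover~\eqref{transv} gives $G'\ge c$ before $\tau$ and $G'\le-c$ after $\tau$. Hence
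\be\label{Gmax}
G(\tau)-G(t)\ge c\,|\tau-t|\qquad\text{for every }t\in[t_0,t_1].
\ee

\step{Step 4. Proof of (ii): a bound on the length.}
Consider $N$ such chains which are pairwise disjoint in $\overline\St$, numbered so that $\Gamma_1<\dots<\Gamma_N$. Let $p_m=(\tau_m,\Gamma_m(\tau_m))$ be their corners and $G_m$ the associated functions. We claim that
\be\label{length}
\sum_{m=1}^{N-1}|p_{m+1}-p_m|\le C_0,
\ee
with $C_0$ independent of $N$ and of the chains.

Let $Z^\eps=(\rho_0^\eps,j_0^\eps)$ be a standard mollification of $Z$, and define $G_m^\eps$ with $Z^\eps$ in place of $Z$. By dominated convergence, $G^\eps_m\to G_m$ uniformly. Set
\[
\ell_m(t):=\int_{\Gamma_m(t)}^{\Gamma_{m+1}(t)}\rho_0^\eps(t,x)\,dx,\qquad
D_m:=\{t_0<t<\tau_m,\ \Gamma_m(t)<x<\Gamma_{m+1}(t)\}.
\]
The divergence theorem in $D_m$ reads
\[
\ell_m(\tau_m)=\ell_m(t_0)+\int_{D_m}\dv Z^\eps+G^\eps_{m+1}(\tau_m)-G^\eps_m(\tau_m).
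\]
We add $G^\eps_{m+1}(\tau_{m+1})-G^\eps_{m+1}(\tau_m)$ to both sides and sum over $m$. The sets $D_m\subset Q$ are disjoint and the last terms telescope, so that
\begin{multline*}
\sum_{m=1}^{N-1}\big[\ell_m(\tau_m)+G^\eps_{m+1}(\tau_{m+1})-G^\eps_{m+1}(\tau_m)\big]\\
\le\int_{\Gamma_1(t_0)}^{\Gamma_N(t_0)}\rho_0^\eps(t_0,x)\,dx+\int_Q|\dv Z^\eps|+G^\eps_N(\tau_N)-G^\eps_1(\tau_1).
\end{multline*}
For small $\eps$, the right-hand side is bounded by a constant $C_1$ which depends only on $Q$, $L$, $\|Z\|_\infty$ and the mass of $\dv Z$ near $\overline Q$. Using $\rho^\eps_0\ge c$ and~\eqref{Gmax}, and letting $\eps\downarrow0$, we get
\[
c\sum_{m=1}^{N-1}\big[\Gamma_{m+1}(\tau_m)-\Gamma_m(\tau_m)+|\tau_{m+1}-\tau_m|\big]\le C_1.
\]
Since $\Gamma_{m+1}$ is $L$-Lipschitz, this gives~\eqref{length} with $C_0=(1+L)C_1/c$.

By Remark~\ref{rem:select} and a passage to the limit, every finite subset of $\supp\sigma$ lies on a polygonal curve of length at most $C_0$. We apply this to an increasing sequence of finite sets whose union is dense in $\supp\sigma$. The Arzel\`a--Ascoli theorem then provides a Lipschitz curve containing $\supp\sigma$.
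\end{proof}

\subsection{The scalar case}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Let $W_\xi:=(u-\xi,f(u)-f(\xi))$, and let $\Xi$ be the set of $\xi$ for which $\kappa_\xi$ is a Radon measure. For $\xi\in\Xi$, the fields $V_1=\un_{\{u>\xi\}}W_\xi$ and $V_2=-\un_{\{u<\xi\}}W_\xi$ satisfy~\eqref{cone}. Since $\dv W_\xi=0$, both have divergence $\kappa_\xi$. By Theorem~\ref{thm:planar}(i), $\kappa_\xi$ is concentrated on a countable union $J_\xi$ of Lipschitz graphs.

Let $J$ be the union of the sets $J_\xi$ over a countable dense subset of $\Xi$. The map $\xi\mapsto\un_{\{u>\xi\}}W_\xi$ is continuous with values in $L^\infty$. Lemma~\ref{lem:density} thus gives $|\kappa_\xi|(J_\xi\sm J)=0$ for every $\xi\in\Xi$.
\end{proof}

\section{The case of systems}

\subsection{One-sided entropy pairs}\label{sec:onesided}

Up to additive constants, entropy pairs correspond through $\alpha_j=\pt_j\eta$ to the smooth solutions of
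\be\label{darboux}
\pt_k\alpha_j=c_{jk}\alpha_j+c_{kj}\alpha_k\quad\text{for }j\ne k,\qquad\text{where}\quad c_{jk}:=\frac{\pt_k\lambda_j}{\lambda_k-\lambda_j}.
\ee
Indeed,~\eqref{darboux} says that the forms $\sum\alpha_j\,dw_j$ and $\sum\lambda_j\alpha_j\,dw_j$ are closed. The next lemma is a classical theorem of Darboux~\cite{Dar}, see also~\cite{Tsa,Ser}. We recall the proof because we need it on the whole box.

\begin{lemma}\label{lem:darboux}
Let $\bar w\in R$ and $\phi_j\in C^\infty(I_j)$ for $1\le j\le n$. There is a unique entropy pair $P$ such that $P(\bar w)=0$ and, for each $j$, $\pt_j\eta=\phi_j(w_j)$ on the line through $\bar w$ parallel to the $j$-th axis. If $\phi_j=0$ for all $j\ne i$, then $P=0$ on $\{w_i=\bar w_i\}$.
\end{lemma}

\begin{proof}
Let $\CC_j(w)$ be the broken line which starts at the point of the $j$-th line with coordinate $w_j$, and reaches $w$ by adjusting the coordinates $k\ne j$ one at a time, in increasing order of $k$. Any solution satisfies
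\be\label{volterra}
\alpha_j(w)=\phi_j(w_j)+\int_{\CC_j(w)}\sum_{k\ne j}(c_{jk}\alpha_j+c_{kj}\alpha_k)\,dw_k.
\ee
With $|\cdot|_1$ the $\ell^1$ norm, the integral of $e^{\Lambda|\cdot-\bar w|_1}$ along $\CC_j(w)$ is at most $n\Lambda^{-1}e^{\Lambda|w-\bar w|_1}$. Hence, for every $m$ and for $\Lambda$ large, the right-hand side of~\eqref{volterra} is a contraction of $C^m(R,\R^n)$ for the norm
\[
\sum_{|\beta|\le m}\Lambda^{-|\beta|}\sup_R\big(e^{-\Lambda|w-\bar w|_1}|\pt^\beta\alpha|\big).
\]
So~\eqref{volterra} has a unique solution, and this solution is smooth. On $\{w_i=\bar w_i\}$ the equations~\eqref{volterra} with $j\ne i$ form a closed system. The last statement follows from uniqueness for that system.

It remains to check that the defects $D_{jk}:=\pt_k\alpha_j-c_{jk}\alpha_j-c_{kj}\alpha_k$ vanish. For distinct $j,k,l$, the quantity $\pt_lD_{jk}-\pt_kD_{jl}$ is the sum of a linear form in $D$ and a linear form in $\alpha$, whose coefficients depend only on the system. The second form vanishes on the gradients of the components of $U$, which solve~\eqref{darboux}. Since $DU$ is invertible, this form is zero.

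By~\eqref{volterra}, $D_{jl}=0$ on the set $R_{jl}$ where $w_m=\bar w_m$ for all $m>l$ with $m\ne j$. For $k<l$ it follows that $\pt_kD_{jl}=0$ on $R_{jl}$, and so $|\pt_lD_{jk}|\les|D|$ there. We follow $\CC_j(w)$ from the end of its segment of direction $k$, where $D_{jk}=0$, and obtain $|D_{jk}(w)|\les\int_{\CC_j(w)}|D|$. The weighted norm with $m=0$ then gives $D=0$.
\end{proof}

We now fix an index $i$ and a line of $R$ parallel to the $i$-th axis, and we write $I_i=[a,b]$. The implicit constants below do not depend on the line. For $\xi\in[a,b]$ and $\phi\in C^\infty([a,b])$, we denote by $P[\xi,\phi]$ the pair of Lemma~\ref{lem:darboux} for the point $\bar w$ of this line with $\bar w_i=\xi$, with $\phi_i=\phi$ and $\phi_j=0$ for $j\ne i$. It vanishes on $\{w_i=\xi\}$.

\begin{lemma}\label{lem:estimates}
There is a function $g$ on $R$, with $1\les g\les1$, such that the following holds. If $P=(\eta,q)=P[\xi,\phi]$ and $\Phi(s):=\big|\int_\xi^s|\phi|\big|$, then
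\be\label{est0}
|P(w)|+|\pt_i\eta(w)-g(w)\phi(w_i)|\les\Phi(w_i)\qquad\text{for }w\in R,
\ee
and
\be\label{est2}
\|P\|_{C^2(R)}\les\|\phi\|_{C^1}.
\ee
\end{lemma}

\begin{proof}
Let $A(s)$ and $B(s)$ be the maxima over $\{w_i=s\}$ of $|\alpha_i|$ and of $\max_{j\ne i}|\alpha_j|$ respectively. For $j\ne i$, the function $\alpha_j$ vanishes on $\{w_i=\xi\}$. Equation~\eqref{darboux} with $k=i$ therefore gives $B(s)\les|\int_\xi^sA|$. Next we solve the linear equation~\eqref{darboux} for $\alpha_i$ along $\CC_i(w)$, which gives
\[
|\alpha_i(w)-g(w)\phi(w_i)|\les B(w_i),\qquad g(w):=\exp\int_{\CC_i(w)}\sum_{k\ne i}c_{ik}\,dw_k.
\]
Thus $A(s)\les|\phi(s)|+|\int_\xi^sA|$, and Gronwall's lemma yields $|\int_\xi^sA|\les\Phi(s)$. Since $\pt_iP=\alpha_i\,(1,\lambda_i)$, we obtain~\eqref{est0}.

We now have $|\alpha|\les\|\phi\|_\infty$, and~\eqref{darboux} gives the same bound for the mixed second derivatives of $\eta$. Differentiating~\eqref{darboux} in $w_j$ gives $\pt_k(\pt_j\alpha_j)=c_{jk}\,\pt_j\alpha_j+O(\|\phi\|_\infty)$ for $k\ne j$. At the starting point of $\CC_j(w)$, the function $\pt_j\alpha_j$ equals $\phi'(w_i)$ if $j=i$ and $0$ otherwise. Integrating along $\CC_j(w)$ and using $\pt_jq=\lambda_j\alpha_j$, we get~\eqref{est2}.
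\end{proof}

For an integer $K\ge1$ and $\xi\in[a,b]$ we define
\[
\phi_\xi(s):=\cosh(K(s-\xi)),\qquad S_\xi:=P[\xi,\phi_\xi],\qquad S_\xi^\pm:=\pm\un_{\{\pm(w_i-\xi)>0\}}\,S_\xi.
\]
We write $S^\pm_\xi=(\eta_\xi^\pm,q_\xi^\pm)$, and $S^\pm_{\xi,K}$ when the value of $K$ matters. Note that $S_\xi=S_\xi^+-S_\xi^-$.

\begin{lemma}\label{lem:S}
There is an integer $K_0\les1$ such that the following properties hold for every $K\ge K_0$.
\begin{enumerate}[(i)]
\item We have $\eta^\pm_\xi>0$ on $\{\pm(w_i-\xi)>0\}$, and on the whole of $R$,
\[
|q_\xi^\pm|\les\eta_\xi^\pm,\qquad|q^\pm_\xi-\lambda_i\eta^\pm_\xi|\les K^{-1}\eta^\pm_\xi.
\]
\item The maps $S_\xi^\pm$ are uniform limits of entropy pairs, and $\xi\mapsto S_\xi^\pm$ is continuous with values in $C^0(R)$.
\item If $\xi_0\in[a,b]$, $\psi\in C^\infty([a,b])$ and $\phi(s)=\int_{\xi_0}^s\psi(\xi)\phi_\xi(s)\,d\xi$, then
\be\label{repr}
P[\xi_0,\phi]=\int_{\xi_0}^b\psi(\xi)S_\xi^+\,d\xi+\int_a^{\xi_0}\psi(\xi)S_\xi^-\,d\xi.
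\ee
Every smooth $\phi$ with $\phi(\xi_0)=0$ has this form, with $\psi(\xi)=\phi'(\xi)-K^2\int_{\xi_0}^\xi\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\phi=\phi_\xi$ we have $\Phi(s)=K^{-1}\sinh(K|s-\xi|)$. Hence $\Phi\le\phi/K$ and $|\int_\xi^s\Phi|\le\Phi(s)/K$. For $K$ large,~\eqref{est0} gives $\pt_i\eta\gtrsim\phi(w_i)$. So on $\{\pm(w_i-\xi)>0\}$ we have $\Phi(w_i)\les\eta^\pm_\xi$ and $|S_\xi^\pm|\les\Phi(w_i)$. The last bound follows by integrating from $\{w_i=\xi\}$ the identity
\be\label{relflux}
\pt_i(q-\lambda_i\eta)=-\eta\,\pt_i\lambda_i,
\ee
which holds for every entropy pair.

(ii) and (iii). By~\eqref{est0}, the map $P[\xi_0,\cdot]$ extends to a bounded linear map from $L^1(a,b)$ to $C^0(R)$. Let $\xi\ge\xi_0$ and let $\phi$ be smooth and vanish on $[a,\xi]$. By~\eqref{est0}, $P[\xi_0,\phi]$ vanishes on $\{w_i\le\xi\}$, so it equals $P[\xi,\phi]$ by uniqueness. Using~\eqref{est0} again, we see that $|P[\xi,\phi]-S_\xi|\les\int_\xi^b|\phi-\phi_\xi|$ on $\{w_i\ge\xi\}$. Letting $\phi$ tend to $\phi_\xi\un_{(\xi,b]}$ in $L^1$, and arguing in the same way on the other side, we get
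\[
S_\xi^+=P[\xi_0,\phi_\xi\un_{(\xi,b]}]\quad\text{for }\xi\ge\xi_0,\qquad
S_\xi^-=P[\xi_0,-\phi_\xi\un_{[a,\xi)}]\quad\text{for }\xi\le\xi_0.
\]
The choices $\xi_0=a$ and $\xi_0=b$ give (ii). Identity~\eqref{repr} follows by applying $P[\xi_0,\cdot]$ to
\[
\phi=\int_{\xi_0}^b\psi(\xi)\,\phi_\xi\un_{(\xi,b]}\,d\xi-\int_a^{\xi_0}\psi(\xi)\,\phi_\xi\un_{[a,\xi)}\,d\xi.
\]
The last statement is the variation of constants formula for $\Theta''-K^2\Theta=\psi$, where $\Theta(s)=\int_{\xi_0}^s\phi$.
\end{proof}

\subsection{Decomposition along the levels of a Riemann invariant}\label{sec:levels}

From now on $w$ is a solution with finite entropy production. We introduce the distributions
\[
\kappa_\xi^\pm:=\dv S_\xi^\pm(w),\qquad\text{which satisfy}\quad\kappa_\xi^+-\kappa_\xi^-=\mu_{S_\xi}.
\]

\begin{lemma}\label{lem:finite}
For every $K\ge K_0$ and every open set $\Om'\Subset\Om$,
\[
\int_a^b\big(|\kappa_\xi^+|(\Om')+|\kappa_\xi^-|(\Om')\big)\,d\xi<\infty.
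\]
In particular, $\kappa_\xi^+$ and $\kappa_\xi^-$ are Radon measures on $\Om$ for almost every $\xi$.
\end{lemma}

\begin{proof}
By~\eqref{fep} and~\eqref{est2} it suffices to consider $\kappa_\xi^+$. Choose functions $\vhi_k\in C^\infty_c(\Om')$ with $|\vhi_k|\le1$ such that, for every $\xi$,
\[
|\kappa^+_\xi|(\Om')=\sup_k|\langle\kappa^+_\xi,\vhi_k\rangle|\in[0,\infty].
\]
Let $\psi_1,\dots,\psi_N$ be smooth functions with $\sum|\psi_k|\le1$, and set $P_k:=\int_a^b\psi_k(\xi)S^+_\xi\,d\xi$. By~\eqref{repr} with $\xi_0=a$ and by~\eqref{est2}, these are entropy pairs, and $\|\sum\pm P_k\|_{C^2}\le C_K$ for every choice of signs. Applying~\eqref{fep} to each of the $2^N$ choices gives $\sum|\mu_{P_k}|\le C_K\nu$. Therefore
\[
\int_a^b\sum_k\psi_k(\xi)\langle\kappa_\xi^+,\vhi_k\rangle\,d\xi=\sum_k\int\vhi_k\,d\mu_{P_k}\le C_K\,\nu(\Om').
\]
Taking the supremum over $(\psi_k)$, we obtain $\int_a^b\max_{k\le N}|\langle\kappa_\xi^+,\vhi_k\rangle|\,d\xi\le C_K\nu(\Om')$. We conclude by monotone convergence.
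\end{proof}

We can now define the set $J$ of Theorem~\ref{thm:main}. We take a finite measure equivalent to $\nu$ and maximize it over the $1$-rectifiable subsets of $\Om$. The maximum is attained because this class is stable under countable unions. A maximizer $J$ satisfies
\be\label{defJ}
\nu(\Sigma\sm J)=0\qquad\text{for every $1$-rectifiable set }\Sigma\subset\Om.
\ee
For a Borel set $B\Subset\Om$ we define
\[
M(B):=\sup\{|\mu_P|(B):\ \|P\|_{C^2(R)}\le1\}\le\nu(B)<\infty.
\]
The next estimate is the central one. It requires neither (a) nor (b).

\begin{proposition}\label{prop:L1}
Let $B\Subset\Om$ be a Borel set disjoint from $J$. If $\xi_0\in[a,b]$, $\phi\in C^\infty([a,b])$ and $\phi(\xi_0)=0$, then
\be\label{L1}
|\mu_{P[\xi_0,\phi]}|(B)\les\|\phi'\|_{L^1}\,M(B).
\ee
\end{proposition}

\begin{proof}
We take $K=K_0$.

\step{Step 1. A single level.}
Let $\xi$ be such that $\kappa_\xi^\pm$ are Radon measures. By Lemma~\ref{lem:S}(i), the fields $S_\xi^+(w)$ and $S_\xi^-(w)$ satisfy~\eqref{cone}. Theorem~\ref{thm:planar}(i) provides a $1$-rectifiable set $\Sigma$ outside which the densities of $\kappa_\xi^+$ and $\kappa_\xi^-$ with respect to $|\kappa_\xi^+|+|\kappa_\xi^-|$ have a nonpositive product. Hence
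\[
|\kappa_\xi^+|+|\kappa_\xi^-|=|\kappa_\xi^+-\kappa_\xi^-|=|\mu_{S_\xi}|\qquad\text{on }\Om\sm\Sigma.
\]
By~\eqref{fep} and~\eqref{defJ}, the production of every entropy pair vanishes on $\Sigma\sm J$. Lemmas~\ref{lem:S}(ii) and~\ref{lem:density} show that $\kappa_\xi^\pm$ vanish there as well. Together with~\eqref{est2}, this gives
\be\label{onelevel}
|\kappa_\xi^+|(B)+|\kappa_\xi^-|(B)\le|\mu_{S_\xi}|(B)\les M(B).
\ee

\step{Step 2. Integration over the levels.}
Let $\psi$ be associated with $\phi$ as in Lemma~\ref{lem:S}(iii). Since $\phi(\xi_0)=0$, we have $\|\psi\|_{L^1}\les\|\phi'\|_{L^1}$. By~\eqref{repr},
\[
\mu_{P[\xi_0,\phi]}=\int_{\xi_0}^b\psi(\xi)\,\kappa_\xi^+\,d\xi+\int_a^{\xi_0}\psi(\xi)\,\kappa_\xi^-\,d\xi
\]
in the sense of distributions. By Lemma~\ref{lem:finite} and a monotone class argument, this identity can be tested against bounded Borel functions with compact support. We conclude with~\eqref{onelevel}.
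\end{proof}

\subsection{Rectifiability of the entropy production}\label{sec:rect}

The monotonicity of $\lambda_i$ is used only in the following lemma.

\begin{lemma}\label{lem:separate}
Assume that (a) holds for the index $i$, and let $a\le s<s'\le b$. Let $P$ and $P'$ be entropy pairs such that $P=0$ on $\{w_i\le s'\}$ and $P'=0$ on $\{w_i\ge s\}$. Then the restrictions of $\mu_P$ and $\mu_{P'}$ to $\Om\sm J$ are mutually singular.
\end{lemma}

\begin{proof}
By continuity, $\lambda_i$ has the same direction of monotonicity on all the segments. Reversing the coordinate $w_i$ if necessary, we assume that it is increasing. By Lemma~\ref{lem:finite} we can choose $s<\xi_-<\xi_+<s'$ such that $\kappa^\pm_\xi$ are Radon measures for $\xi\in\{\xi_-,\xi_+\}$ and for every integer $K\ge K_0$. We set
\[
Z=(\eta_Z,q_Z):=S^+_{\xi_-,K_0}+S^-_{\xi_+,K_0}.
\]
For $V=(\eta_V,q_V)$ we write $r_V:=q_V-\lambda_i\eta_V$, so that $Z\wedge V=\eta_Zr_V-r_Z\eta_V$.

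By Lemma~\ref{lem:S}(i), $\eta_Z>0$ on $R$. By~\eqref{relflux} and the strict monotonicity of $\lambda_i$, we have $r_Z<0$ on $\{w_i\ge\xi_+\}$ and $r_Z>0$ on $\{w_i\le\xi_-\}$. By compactness there is $c>0$ such that
\[
\eta_Z\ge c\ \text{ on }R,\qquad r_Z\le-3c\ \text{ on }\{w_i\ge\xi_+\},\qquad r_Z\ge3c\ \text{ on }\{w_i\le\xi_-\}.
\]
Now let $V:=S^+_{\xi_+,K}$ and $V':=S^-_{\xi_-,K}$. For $K$ large, Lemma~\ref{lem:S}(i) gives
\[
Z\wedge V\ge2c\,\eta_V,\qquad Z\wedge V'\le-2c\,\eta_{V'}.
\]
The function $\eta_V$ is bounded below by a positive constant on $\{w_i\ge s'\}$, outside which $P$ vanishes. The same is true of $\eta_{V'}$ and $P'$ on $\{w_i\le s\}$. Hence, for some small $\eps>0$ and for all $\eps_1,\eps_2\in\{0,\eps\}$, the fields
\[
V_1=(V+\eps_1P)(w),\qquad V_2=(V'+\eps_2P')(w),\qquad Z(w)
\]
satisfy~\eqref{cone} and~\eqref{transv}, and their divergences are Radon measures.

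We apply Theorem~\ref{thm:planar}(ii) to the four choices of $(\eps_1,\eps_2)$. Outside a $1$-rectifiable set $\Sigma$, each of the two measures $\dv V_1$ is singular with respect to each of the two measures $\dv V_2$. Taking differences, we see that $\mu_P$ and $\mu_{P'}$ are mutually singular outside $\Sigma$. By~\eqref{defJ}, both vanish on $\Sigma\sm J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta>0$, to be fixed in Step 2. Given an interval $[s,s']\subset I_i$, we say that a Borel set $B$ is \emph{$i$-adapted} to $[s,s']$ if $|\mu_P|(B)=0$ for every entropy pair $P$ which vanishes on $\{w_i\le s'\}$, and for every entropy pair which vanishes on $\{w_i\ge s\}$.

\step{Step 1. Localization in the state space.}
We claim that, for each $i$, the set $\Om\sm J$ is a finite union of Borel sets which are $i$-adapted to intervals of length at most $\delta$. Under (b) this is clear. Indeed, if $w_i$ takes its values in $[s,s']$, then $P(w)=0$ for all the pairs in question.

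Assume (a), and choose $a=s_0<\dots<s_N=b$ with steps at most $\delta/2$. Among the pairs vanishing on $\{w_i\le s_k\}$, pick a countable family which is dense for the $C^2$ norm. Let $A_k^+$ be the union over this family of the sets $\{d\mu_P/d\nu\ne0\}$. By~\eqref{fep}, $A_k^+$ carries the production of every pair vanishing on $\{w_i\le s_k\}$. We define $A_k^-$ in the same way from the pairs vanishing on $\{w_i\ge s_k\}$. We can take $A_N^+=A_0^-=\varnothing$. By Lemma~\ref{lem:separate},
\[
\nu\big((A_k^+\cap A_{k-1}^-)\sm J\big)=0\qquad\text{for }1\le k\le N.
\]
Therefore $\Om\sm(J\cup A_1^+)$ is $i$-adapted to $[s_0,s_1]$, and $A_k^+\sm(J\cup A_{k+1}^+)$ is $i$-adapted to $[s_{k-1},s_{k+1}]$ for $1\le k<N$. These sets cover $\Om\sm J$, which proves the claim.

Taking intersections over $i$ and exhausting $\Om$, we write $\Om\sm J$ as a countable union of Borel sets $B\Subset\Om$ with the following property. For every $i$, the set $B$ is $i$-adapted to some interval $I_i'\subset I_i$ of length at most $\delta$.

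\step{Step 2. Absorption.}
Fix such a set $B$ and a point $\bar w\in I_1'\times\dots\times I_n'$. Let $P$ be an entropy pair with $\|P\|_{C^2}\le1$. Since $DU(\bar w)$ is invertible, there is a trivial pair $P_0$, with $\|P_0\|_{C^2}\les1$, such that $P-P_0$ and its first derivatives vanish at $\bar w$. By the uniqueness in Lemma~\ref{lem:darboux},
\[
P-P_0=\sum_{i=1}^nP^i[\bar w_i,\phi_i],\qquad\text{with}\quad\phi_i(\bar w_i)=0,\quad\|\phi_i'\|_\infty\les1.
\]
Here $P^i[\cdot,\cdot]$ denotes the construction of Section~\ref{sec:onesided} for the index $i$ and the line through $\bar w$.

Write $I'_i=[s,s']$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[s,s']$, supported in $[s-\delta,s'+\delta]$, and such that $|\chi'|\le2/\delta$. The function $(1-\chi)\phi_i$ is the sum of a smooth function vanishing on $(-\infty,s']$ and a smooth function vanishing on $[s,\infty)$. By~\eqref{est0}, the corresponding pairs vanish on $\{w_i\le s'\}$ and on $\{w_i\ge s\}$ respectively. Their productions thus vanish on $B$.

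For the remaining part we have $|\phi_i|\les\delta$ on the support of $\chi$, so that $\|(\chi\phi_i)'\|_{L^1}\les\delta$. Since $\mu_{P_0}=0$, Proposition~\ref{prop:L1} gives
\[
|\mu_P|(B)\le\sum_{i=1}^n\big|\mu_{P^i[\bar w_i,\chi\phi_i]}\big|(B)\les\delta\,M(B).
\]
Taking the supremum over $P$, we obtain $M(B)\le C\delta M(B)$, where $C$ depends only on $R$, $U$ and $F$. We choose $\delta:=1/(2C)$. As $M(B)$ is finite, we get $M(B)=0$.

Every $\mu_P$ is therefore concentrated on $J$. By~\eqref{density} it is absolutely continuous with respect to the $\sigma$-finite measure $\HH^1\restr J$, and the theorem follows.
\end{proof}

\subsection{A system for which concentration fails}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]~

\step{Step 1. The system.}
We identify $\R^2$ with $\mathbb C$ and set
\[
R:=[2,3]\times[0,2\pi],\qquad z(s):=2^{s/2\pi}e^{\mathrm is},\qquad U(w):=w_1\,z(w_2),\qquad F(w):=-z(w_2).
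\]
Since $z'/z$ is not real, $DU$ is invertible. Since $z(2\pi)=2z(0)$ and $3<2\cdot2$, the map $U$ is injective on $R$. Condition~\eqref{hyp} holds with $\lambda_1=0$ and $\lambda_2=-1/w_1$. Solving $\pt_iq=\lambda_i\pt_i\eta$, we find that the entropy pairs are
\be\label{pairsex}
P=\big(H(w_1)+w_1G(w_2),\,-G(w_2)\big),
\ee
with $G$ and $H$ smooth. Moreover $\|G\|_\infty+\|H'\|_\infty\les\|P\|_{C^2}$.

\step{Step 2. The solution.}
For $y\in(0,1)$ with binary digits $(y_k)_{k\ge1}$, let $X(y):=\sum_{k\ge1}y_{k^2}2^{-k}$. Let $\mathfrak m$ be the image of the Lebesgue measure under $y\mapsto(X(y),y)$. Both marginals of $\mathfrak m$ are the Lebesgue measure on $(0,1)$. Belonging to a given dyadic square of side $2^{-k}$ prescribes at least $2k-\sqrt k$ digits of $y$, so such a square has mass at most $2^{-2k+\sqrt k}$. Hence $\mathfrak m$ vanishes on the Borel sets of dimension less than $2$.

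For $(x,y)\in(0,1)^2$ we define
\[
T(x,y):=y-2x-\tfrac12\,\mathfrak m\big((0,x)\times(0,y)\big),\qquad\Psi(x,y):=(T(x,y),x).
\]
The function $T$ is Lipschitz. With $E:=\{(x,y):X(y)<x\}$, it satisfies
\[
\pt_yT=1-\tfrac12\un_E,\qquad2\le-\pt_xT\le\tfrac52,\qquad-\pt_y\pt_xT=\tfrac12\mathfrak m.
\]
Thus $\Psi$ is a bi-Lipschitz map from $(0,1)^2$ onto an open set $\Om$. We define $w:\Om\to R$ and a Lipschitz function $h$ on $\Om$ by
\[
w_1\circ\Psi:=-\pt_xT,\qquad w_2\circ\Psi:=2\pi\un_E,\qquad h\circ\Psi:=y.
\]
Differentiating $T(x,h(t,x))=t$ gives $\pt_th=z(w_2)$ and $\pt_xh=w_1z(w_2)$ almost everywhere. So $U(w)=\pt_xh$ and $F(w)=-\pt_th$, and $w$ solves~\eqref{system}.

\step{Step 3. The productions.}
By a change of variables, the distribution $\pt_tH(w_1)$ is the image under $\Psi$ of $\pt_yH(-\pt_xT)$. The function $-\pt_xT$ is nondecreasing in $y$, with derivative $\mathfrak m/2$. Setting $\nu_0:=\frac12\Psi_\#\mathfrak m$, we deduce that
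\[
\pt_tw_1=\nu_0,\qquad|\pt_tH(w_1)|\le\|H'\|_\infty\,\nu_0.
\]
Since $w_2$ takes only the values $0$ and $2\pi$, we have $G(w_2)=\alpha+\beta z(w_2)$, where $\alpha=2G(0)-G(2\pi)$ and $\beta=G(2\pi)-G(0)$. By~\eqref{system}, the production of the pair~\eqref{pairsex} is
\[
\mu_P=\pt_tH(w_1)+\alpha\,\pt_tw_1.
\]
Hence~\eqref{fep} holds with a multiple of $\nu_0$. The pair $P=(w_1,0)$ has production $\nu_0\ne0$. As $\Psi$ is bi-Lipschitz, $\nu_0$ vanishes on every Borel set of dimension less than $2$.
\end{proof}

\end{document}
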